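# The Brenier–McCann theorem for generic sub-Riemannian structures, in corank two, and in dimension at most five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and uniqueness of optimal transport maps for the squared sub-Riemannian distance, from an absolutely continuous source to an arbitrary target. The theorem holds for generic distributions of every rank, for all distributions of corank at most two, and for all distributions on manifolds of dimension at most five. The metric is any complete smooth one. We assume no analyticity, equiregularity, Lipschitz regularity of the distance, or non-branching.

## 1. Introduction

Let $M$ be a connected smooth $n$-manifold. Let $\Delta$ be a smooth bracket-generating distribution of rank $r$, with $2\le r<n$, carrying a smooth metric whose distance $d$ is complete. "Almost every" refers to Lebesgue measure in charts.

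The sub-Riemannian Monge problem asks whether the Brenier–McCann theorem holds for the cost $c=d^2/2$. That is, if $\mu$ is absolutely continuous, is the optimal plan from $\mu$ to $\nu$ unique and induced by a map?

### Previous results

Ambrosio and Rigot [AR] solved the problem on Heisenberg groups, and Agrachev and Lee [AL] for two-generating distributions. Figalli and Rifford [FR] also covered dimension three, corank one, medium-fat distributions, and generic distributions of rank at least three. These proofs use local Lipschitz regularity of $d$ in charts off the diagonal, which fails along the usual singular geodesics of rank-two distributions.

A second approach uses measure contraction and non-branching [CH, CM]. The measure contraction property already fails on the Engel group [BR].

Beyond the Lipschitz setting, Badreddine [B] treated *real-analytic* rank-two structures in dimension four for which $\Delta+[\Delta,\Delta]$ has rank three everywhere. Han and Zhu [HZ] (October 2026) record the higher-step problem as open, and cite Badreddine's theorem as the known case.

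### New results

Let $\Delta^k_x$ be the span at $x$ of the brackets of at most $k$ sections of $\Delta$. Modulo $\Delta_x^{k-1}$, a bracket of $k$ sections depends only on their values at $x$. So for $\xi\in\Delta_x$ the following subspaces are well defined, where $Y,Y'$ range over sections of $\Delta$:
$$
S_x(\xi)=\Delta^2_x+\operatorname{span}\{[Y,[Y',\xi]]\},\qquad
C_x(\xi)=\Delta^3_x+\operatorname{span}\{[Y,[Y,[Y,\xi]]]\}.
$$

**Theorem 1.** *Assume one of the following.*

- **(a)** *$\dim M\le5$.*
- **(b)** *$\Delta^2_x$ has codimension at most one for a.e. $x$. This holds whenever $\Delta$ has corank at most two.*
- **(c)** *$r=2$ and $\Delta^3_x$ has codimension at most one for a.e. $x$.*
- **(d)** *For a.e. $x$, $S_x(\xi)=T_xM$ for every nonzero $\xi\in\Delta_x$.*
- **(e)** *$\Delta$ is generic: it belongs to the Whitney $C^\infty$ open and dense set $\mathcal O_r$ of rank-$r$ distributions recalled in Section 5.*
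- **(f)** *All singular curves are tangent to one smooth line field contained in $\Delta$.*

*Let $\mu,\nu$ be probability measures on $M$ with finite optimal cost, and let $\mu$ be absolutely continuous. Then the optimal plan is unique and is induced by a map $T$. For $\mu$-a.e. $x$ there is exactly one minimizing geodesic from $x$ to $T(x)$. In cases (a)–(e) this geodesic is normal.*

Case (e) settles the generic Monge problem, where rank two was the missing case. Cases (a) and (b) raise the unconditional results from dimension three to five and from corank one to two. In particular, they remove both of Badreddine's hypotheses. Case (c) includes the Cartan group and all $(2,3,5)$ distributions. Case (d) includes the medium-fat distributions, by the Jacobi identity. Case (f) includes the model filiform Carnot groups of every step.

The theorem also applies to the distribution on $\mathbb R^4$ for which the Sard conjecture fails [LRT]. We do not settle the Monge problem for arbitrary distributions.

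**Corollary 2.** *Under any of (a)–(f), $M$ is essentially non-branching. Moreover, the endpoints of singular minimizing geodesics from any given point form a null set.*

The second assertion is the minimizing Sard property. Rifford [R] had proved it in corank two and for generic distributions.

### Method

Our use of flows loosely resembles that of Belotto da Silva, Parusiński and Rifford [BPR]. In the smooth category the bad set cannot be stratified. They instead capture the abnormal directions by smooth vector fields defined across it, and use control of the divergence to show that the flows cannot compress a set of positive measure.

Here the vector fields capture the directions in which the endpoint of a singular geodesic can be moved at linear cost. We need only short times, so bounded divergence suffices. Non-compression lets us compose one-sided estimates that are known only on a measurable set. This produces, almost everywhere, a covector that replaces the differential of the Kantorovich potential (Section 2). We then show that this covector generates every optimal geodesic (Sections 3 and 4).

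Volume estimates along singular curves were used for transport in [B]. One-dimensional differentiation of Denjoy–Young–Saks type was used in [R]. The variations in Section 3 are those behind the Goh and generalized Legendre conditions [ABB] and their higher-order versions [BMS].

### Conventions

Fix global sections $X_1,\dots,X_m$ of $\Delta$ such that $|\xi|=\min\{|e|:\xi=X_e(x)\}$, where $X_e=\sum e_iX_i$. Geodesics are minimizing, have constant speed, and are defined on $[0,1]$ unless stated otherwise. A curve is *singular* if its control is a critical point of the endpoint map.

By completeness, trajectories of integrable controls do not blow up, and any two points are joined by a geodesic. By the ball-box theorem, $d$ is locally Hölder in charts. See [ABB] for these facts.

## 2. A common covector for a Hölder function

Let $\varphi:M\to\mathbb R$ be locally Hölder in charts. A *deformation* of an open set $V$ is a smooth map $(s,x)\mapsto F_s(x)\in M$, defined near $\{0\}\times V$, with $F_0=\mathrm{id}$. Put
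$$
\dot F=\partial_sF|_{s=0},\qquad Q^F_s=\frac{\varphi\circ F_s-\varphi}{s},\qquad D^+_F\varphi=\limsup_{s\downarrow0}Q_s^F .
$$
We identify a vector field $Y$ with its flow $e^{sY}$.

**Lemma 3.** *Let $\mathcal Y$ be a countable set of smooth vector fields and $\mathcal F$ a countable set of deformations, each defined on an open subset of $M$. For a.e. $x$ there is $p\in T_x^*M$ with the following properties.*

1. *$p\cdot Y(x)\le D_Y^+\varphi(x)$ for all $Y\in\mathcal Y$ defined at $x$.*
2. *If the vectors $Y(x)$ with $Y\in\mathcal Y$ and $D^+_Y\varphi(x)<+\infty$ span $T_xM$, then $p\cdot\dot F(x)\le D_F^+\varphi(x)$ for all $F\in\mathcal F$ defined at $x$.*

*Proof.* Work in a chart. Say that $F$ has *slope* $a$ on a measurable set $A$ if $a$ is finite and measurable and $1_A(Q_s^F-a)\to0$ locally in measure as $s\downarrow0$. Passing to an a.e. convergent sequence shows that
$$
a\le D_F^+\varphi\quad\text{a.e. on }A. \tag{1}
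$$

*Step 1: slopes add under composition.* Locally, for small $s$, a deformation $G_s$ is a diffeomorphism onto its image with Jacobian between $1/2$ and $2$. Hence, if $f_s\to0$ locally in measure, so does $f_s\circ G_s$. Together with Lusin's theorem, the Jacobian bound also gives
$$
f\circ G_s\to f\quad\text{locally in measure, for every finite measurable }f. \tag{2}
$$
Suppose $F$ and $G$ have slopes $a$ and $b$ on $A$. Then, locally in measure,
$$
1_A\circ G_s\to1_A,\qquad (1_Aa)\circ G_s\to1_Aa,\qquad \big(1_A(Q^F_s-a)\big)\circ G_s\to0 .
$$
Since $Q_s^{F\circ G}=Q_s^F\circ G_s+Q_s^G$, the deformation $F_s\circ G_s$ has slope $a+b$ on $A$.

*Step 2: one vector field.* Let $A_Y=\{D_Y^+\varphi<+\infty\}$. We claim that there is a function $a_Y$ such that, for every smooth $\tau(s,x)$ with $\tau(0,\cdot)=0$,
$$
F_s(x)=e^{\tau(s,x)Y}(x)\quad\text{has slope}\quad\partial_s\tau(0,\cdot)\,a_Y\quad\text{on }A_Y. \tag{3}
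$$
Note that $\tau$ may have either sign.

On $\{Y=0\}$ take $a_Y=0$. Elsewhere use flow boxes in which $Y=\partial_1$. There $A_Y$ is the increasing union of the sets
$$
B_k=\{x:\varphi(x+se_1)\le\varphi(x)+ks\ \text{ for }0\le s\le1/k\}.
$$
On each segment of length $1/k$ parallel to $e_1$, the restriction of $\varphi-kx_1$ to $B_k$ is nonincreasing, so it extends to a monotone function. By Lebesgue's differentiation theorem and Fubini's theorem, for a.e. $x\in B_k$ there is a finite number $a_Y(x)$ with
$$
\varphi(x+he_1)-\varphi(x)=a_Y(x)h+o(h)\qquad(h\to0,\ x+he_1\in B_k).
$$
These numbers are measurable in $x$ and agree a.e. for different $k$. By (2), $1_{B_k}\circ F_s\to1_{B_k}$ locally in measure. This proves (3) on each $B_k$. Since slopes are unique a.e., (3) follows on $A_Y$.

*Step 3: linear combinations.* Let $Z_i=f_iY_i$ for $1\le i\le k$, with $f_i$ smooth. We claim that $\sum Z_i$ has slope $\sum f_ia_{Y_i}$ on $A=\bigcap A_{Y_i}$.

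The flow of $Z_i$ is a time change of the flow of $Y_i$. By (3), $e^{stZ_i}$ has slope $tf_ia_{Y_i}$ on $A$ for every real $t$.

The free nilpotent Lie group of step $N$ on $k$ generators is generated by the corresponding one-parameter subgroups. Write the exponential of the sum of the generators as a word in these subgroups. The Baker–Campbell–Hausdorff formula then gives, locally uniformly,
$$
e^{st_1Z_{i_1}}\circ\dots\circ e^{st_JZ_{i_J}}=e^{s\sum Z_i}+O(s^{N+1}),
\qquad \sum_{j:\,i_j=i}t_j=1\ \text{ for each }i .
$$
The second identity comes from abelianizing the word. By Step 1, the composition has slope $\sum f_ia_{Y_i}$ on $A$. If $\varphi$ is $\beta$-Hölder, choose $N$ with $\beta(N+1)>1$. The error term then changes $\varphi$ by $o(s)$, which proves the claim.

*Step 4: the covector.* Take $Y_0,\dots,Y_k\in\mathcal Y$. On the open set where $Y_1,\dots,Y_k$ are independent, let $\sum_{i\ge1} f_iY_i$ be the Euclidean orthogonal projection of $Y_0$ onto their span. By Step 3, the field $Y_0-\sum f_iY_i$ has slope $a_{Y_0}-\sum f_ia_{Y_i}$ on $\bigcap_{i\ge0} A_{Y_i}$. This slope vanishes a.e. on the zero set of the field, because the flow fixes that set.

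There are countably many such tuples. So for a.e. $x$, the assignment $Y(x)\mapsto a_Y(x)$, over those $Y\in\mathcal Y$ with $x\in A_Y$, extends to a linear form $p$. Assertion 1 follows from (1).

For assertion 2, let $Y_1,\dots,Y_n\in\mathcal Y$ be a local frame and let $F\in\mathcal F$. By the implicit function theorem,
$$
F_s(x)=e^{\sigma_n(s,x)Y_n}\circ\dots\circ e^{\sigma_1(s,x)Y_1}(x),\qquad \sigma_i(0,\cdot)=0,
$$
with $\sigma_i$ smooth. Thus $F_s=G^n_s\circ\dots\circ G^1_s$, where inductively
$$
G_s^i(z)=e^{\tau_i(s,z)Y_i}(z),\qquad \tau_i(s,\cdot)=\sigma_i(s,\cdot)\circ(G_s^{i-1}\circ\dots\circ G_s^1)^{-1}.
$$
By Steps 1 and 2, $F$ has slope $\sum\partial_s\sigma_i(0,\cdot)a_{Y_i}=p\cdot\dot F$ on $\bigcap A_{Y_i}$. Apply (1) to the countably many frames and deformations. ∎

## 3. Variations of a geodesic

Fix a nonconstant geodesic $\gamma$ from $y$ to $x$, with minimal control $u$. Then $|u(t)|=|\dot\gamma(t)|=d(x,y)$ for a.e. $t$. Let $E$ be the endpoint map from $y$, and put $L=dE_u$.

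Let $P_t$ be the flow of $X_{u(\cdot)}$ from time $t$ to time $1$. For a vector field $Y$ put $Y^t=(P_t)_*Y$. The map $t\mapsto Y^t$ is Lipschitz in every local $C^k$ norm, and
$$
\tfrac{d}{dt}Y^t=[X_{u(t)},Y]^t \tag{4}
$$
at every Lebesgue point of $u$.

For a bounded control $w$, let $\Phi^w$ be the time-one map of the time-dependent field $V_t=X^t_{w(t)}$. Variation of constants gives $E(u+w)=\Phi^w(x)$. In coordinates centred at $x$,
$$
E(u+\varepsilon w)=\varepsilon Lw+\varepsilon^2E_2(w)+\varepsilon^3E_3(w)+O(\varepsilon^4),
$$
where
$$
Lw=\int_0^1V_t(0)\,dt,\qquad E_k(w)=\int_{t_1<\dots<t_k}(V_{t_1}\cdots V_{t_k}\mathrm{id})(0)\,dt_1\cdots dt_k. \tag{5}
$$
In particular, $E_k$ is Lipschitz on bounded subsets of $L^1$.

Let $Jw$ be the $1$-jet at $x$ of the vector field $\int_0^1V_t\,dt$. Call $w$ *silent* if $Jw=0$. In that case $Lw=0$, so $E_2(w)$ and $E_3(w)$ are tangent vectors at $x$, independent of the coordinates.

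If $w$ is silent and $z=O(\varepsilon^2)$, Taylor's formula gives
$$
\Phi^{\varepsilon w}(z)=z+\varepsilon^2E_2(w)+\varepsilon^3E_3(w)+O(\varepsilon^4).
$$
Suppose that $v,w_1,\dots,w_N$ are supported in successive disjoint intervals and that the $w_j$ are silent. Composing the corresponding maps, we obtain
$$
E\Big(u+\varepsilon^2v+\varepsilon\sum a_jw_j\Big)
=\varepsilon^2\Big(Lv+\sum a_j^2E_2(w_j)\Big)+\varepsilon^3\sum a_j^3E_3(w_j)+O(\varepsilon^4). \tag{6}
$$

**Lemma 4.** *Let $t$ be a Lebesgue point of $u$ in the interior of a compact interval $I\subset(0,1)$, and let $k\in\{2,3\}$. Let $B$ be either a bracket of length $k$ of the $X_i$, or $\operatorname{ad}_{X_e}^kX_{u(t)}$ with $e\in\mathbb R^m$. Then, for some $\kappa\ne0$, the vector $\kappa B^t(x)$ is a limit of vectors $E_k(w)$ with $w$ silent and supported in $I$.*

*Proof.* Restrict $J$ to bounded controls supported in $I$, and choose a linear right inverse $R$ on its finite-dimensional image. Then $w-RJw$ is silent. For $w$ bounded in $L^1$,
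$$
E_k(w-RJw)=E_k(w)+O(|Jw|). \tag{7}
$$
Given a bounded $\omega:[0,1]\to\mathbb R^m$, define $w_\tau(t+\tau\theta)=\omega(\theta)/\tau$ for $\theta\in[0,1]$, and $w_\tau=0$ elsewhere. Then $\|w_\tau\|_1=\|\omega\|_1$, and $\Phi^{\varepsilon w_\tau}$ is the time-one map of
$$
dz/d\theta=\varepsilon X^{t+\tau\theta}_{\omega(\theta)}(z).
$$

Suppose first that $B$ is a bracket of length $k$. Take for $\omega$ the piecewise constant control that describes the corresponding commutator of flows. It has mean zero. For the frozen fields $X_i^t$, its time-one map is $\mathrm{id}+\kappa\varepsilon^kB^t+O(\varepsilon^{k+1})$ with $\kappa\neq0$. So $Jw_\tau\to0$ and $E_k(w_\tau)\to\kappa B^t(x)$ as $\tau\to0$. Now apply (7).

In the second case, choose $\chi\in C_c^\infty(0,1)$ with $\int\chi=0$ and $\int\chi^k>0$, and take $\omega=\chi'e$. Put $Y=X_e^t$ and $Z=[X_{u(t)},X_e]^t$. By (4),
$$
X_e^{t+\tau\theta}=Y+\tau\theta Z+o(\tau)
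$$
in every local $C^l$ norm, uniformly in $\theta$. Since $\int\chi'=\int\theta\chi'=0$, we get $Jw_\tau=o(\tau)$.

By (5), dropping the $o(\tau)$ term changes $E_k(w_\tau)$ by $o(\tau)$. After dropping it, the substitution $z=e^{\varepsilon\chi(\theta)Y}(\tilde z)$ gives
$$
d\tilde z/d\theta=\varepsilon\tau\,\theta\chi'(\theta)\,\big((e^{-\varepsilon\chi(\theta)Y})_*Z\big)(\tilde z),
$$
and $z=\tilde z$ at $\theta=0,1$. The Taylor series of $(e^{-\sigma Y})_*Z$ is $\sum_j\sigma^j\operatorname{ad}_Y^jZ/j!$. Therefore
$$
E_k(w_\tau)=\frac{\tau}{(k-1)!}\Big(\int\theta\chi'\chi^{k-1}\Big)\operatorname{ad}_Y^{k-1}Z(x)+o(\tau)
=\frac{\tau}{k!}\Big(\int\chi^k\Big)B^t(x)+o(\tau).
$$
By (7), the silent controls $\tau^{-1/k}(w_\tau-RJw_\tau)$ have the required property. ∎

Define
$$
\mathcal S_\delta=\operatorname{im}L+\operatorname{span}\{E_2(w): w\text{ silent, with compact support in }(1-\delta,1)\}.
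$$
These subspaces decrease as $\delta\downarrow0$, so they are constant for small $\delta$. Call the limit $\mathcal S(\gamma)$.

Call a covector $\alpha\in T_x^*M$ *cubic* if, for every $\delta>0$, there is a silent $w$ with compact support in $(1-\delta,1)$ and $\alpha\cdot E_3(w)\ne0$.

**Lemma 5.**

1. *For a.e. $t$ near $1$, $(P_t)_*S_{\gamma(t)}(\dot\gamma(t))\subset\mathcal S(\gamma)$.*
2. *There is a nonzero $\xi\in\Delta_x$ such that $S_x(\xi)\subset\mathcal S(\gamma)$, and such that every covector annihilating $\mathcal S(\gamma)$ but not $C_x(\xi)$ is cubic.*

*Proof.* By (5), $X_i^t(x)\in\operatorname{im}L$ for all $t$. By Lemma 4 and continuity, $[X_i,X_j]^t(x)\in\mathcal S(\gamma)$ for all $t$ near $1$. Differentiating with (4) gives $[X_{u(t)},[X_i,X_j]]^t(x)\in\mathcal S(\gamma)$ for a.e. such $t$.

By the Jacobi identity, the part of $[X_i,[X_j,X_{u(t)}]]^t(x)$ that is antisymmetric in $i,j$ therefore lies in $\mathcal S(\gamma)$. So does the symmetric part, by Lemma 4 and polarization in $e$. This proves assertion 1.

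Choose Lebesgue points $t_l\to1$ at which these inclusions hold, with $|X_{u(t_l)}(\gamma(t_l))|=d(x,y)$ and $u(t_l)\to u_*$. Then $\xi=X_{u_*}(x)$ is nonzero. Since $P_{t_l}\to\mathrm{id}$ smoothly, passing to the limit in the spanning vectors gives $S_x(\xi)\subset\mathcal S(\gamma)$.

Let $\alpha$ annihilate $\mathcal S(\gamma)$, and hence $\Delta_x^2$, but not $C_x(\xi)$. Then $\alpha$ is nonzero on a bracket of length three of the $X_i$, or on some $\operatorname{ad}_{X_e}^3X_{u_*}(x)$. For large $l$ it is nonzero on the corresponding vector $B^{t_l}(x)$. By Lemma 4, $\alpha$ is cubic. ∎

## 4. Moving the endpoint along a vector field

The potential is only Hölder, so reaching a prescribed curve to first order is not enough. We reach orbits of prescribed vector fields exactly.

**Proposition 6.** *Let $\gamma$ be as in Section 3. Let $Y_1,\dots,Y_h$ be smooth vector fields whose values at $x$ form a basis of $\mathcal S(\gamma)$, and put $Y_b=\sum b_iY_i$. Assume:*

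- *either $h=n$, or $h=n-1$ and $\mathcal S(\gamma)$ is the kernel of a cubic covector;*
- *$\varphi-c(\cdot,y)$ has a maximum at $x$;*
- *$p\in T_x^*M$ satisfies $p\cdot Y_b(x)\le D^+_{Y_b}\varphi(x)$ for all $b\in\mathbb Q^h$.*

*Then $p\circ L=\langle u,\cdot\rangle_{L^2}$. Moreover, the vectors $Y_b(x)$ with $b\in\mathbb Q^h$ and $D^+_{Y_b}\varphi(x)<+\infty$ span $\mathcal S(\gamma)$.*

*Proof.* We treat the case $h=n-1$. If $h=n$, omit the last coordinate $\zeta$ and everything involving the numbers $c_j$.

Complete the $Y_i$ to a frame by a field $Y_n$, and use the coordinates $(b,\zeta)\mapsto e^{\zeta Y_n}e^{Y_b}(x)$. In these coordinates,
$$
e^{sY_b}(x)=(sb,0),\qquad\mathcal S(\gamma)=\mathbb R^h\times\{0\},
$$
and $d\zeta$ is cubic.

*Step 1: choice of variations.* Let $H$ be the space of bounded controls supported in $[0,1-\delta]$. Take $\delta$ so small that $LH=\operatorname{im}L$ and $\mathcal S_\delta=\mathcal S(\gamma)$.

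Choose silent controls $w_1,\dots,w_N$, supported in successive disjoint compact subintervals of $(1-\delta,1)$, such that:

- the vectors $q_j=E_2(w_j)\in\mathcal S(\gamma)$, together with $\operatorname{im}L$, span $\mathcal S(\gamma)$;
- at least $n$ of the numbers $c_j=d\zeta\cdot E_3(w_j)$ are nonzero.

They can be chosen one at a time, because both kinds of variation are available arbitrarily close to $t=1$. Put $w_a=\sum a_jw_j$ and
$$
G(v,a)=\Big(Lv+\sum a_j^2q_j,\ \sum c_ja_j^3\Big)\in\mathbb R^h\times\mathbb R,\qquad v\in H,\ a\in\mathbb R^N .
$$

*Step 2: a regular zero of the cubic.* We claim that there is $\bar a$ such that:

- (i) $\sum c_j\bar a_j^3=0$;
- (ii) $G$ is a submersion at $(v,\bar a)$ for every $v$;
- (iii) $\langle u,w_a\rangle\le0$ for all $a$ near $\bar a$.

Suppose all $a_j\ne0$. Then the first component of $G$ is a submersion. If $G$ is not, there is a linear form $\ell$ on $\mathbb R^h$ with $c_ja_j=\ell(q_j)$ for all $j$. The map $a\mapsto(c_ja_j)_j$ has rank at least $n>h$. So such points $a$ lie in a fixed proper subspace $\Pi\subset\mathbb R^N$.

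The set
$$
\Sigma=\Big\{a:\sum c_ja_j^3=0,\ \text{all }a_j\ne0\Big\}
$$
is a nonempty smooth hypersurface with normal $(c_ja_j^2)_j$. At least three $c_j$ are nonzero, so the direction of this normal is nowhere locally constant. Hence every hyperplane meets $\Sigma$ in a nowhere dense subset.

Choose $\bar a\in\Sigma\setminus\Pi$. If the linear form $a\mapsto\langle u,w_a\rangle$ is nonzero, choose $\bar a$ outside its kernel as well. Replacing $\bar a$ by $-\bar a$ if necessary gives (i)–(iii). These properties also hold for $\eta\bar a$, for every $\eta>0$.

*Step 3: reaching an orbit.* Fix $v_0\in H$ and $\eta>0$. Restrict $v$ to a finite-dimensional subspace of $H$ that contains $v_0$ and is mapped onto $\operatorname{im}L$. Define
$$
G_\varepsilon(v,a)=(\varepsilon^{-2}b,\ \varepsilon^{-3}\zeta),\qquad\text{where }(b,\zeta)=E(u+\varepsilon^2v+\varepsilon w_a).
$$
By (6) and smoothness of the endpoint map, $G_\varepsilon(v,a)$ extends smoothly to $\varepsilon=0$, with $G_0=G$.

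By (i) and (ii), every rational $b$ near $Lv_0+\eta^2\sum\bar a_j^2q_j$ satisfies $(b,0)=G(v,a)$ for some $(v,a)$ near $(v_0,\eta\bar a)$. We can take $(v,a)$ to converge to $(v_0,\eta\bar a)$ as $b$ converges to that vector.

Fix such a $b$. The implicit function theorem gives $(v_\varepsilon,a_\varepsilon)\to(v,a)$ with $G_\varepsilon(v_\varepsilon,a_\varepsilon)=(b,0)$. This means that
$$
E(u+\varepsilon^2v_\varepsilon+\varepsilon w_{a_\varepsilon})=e^{\varepsilon^2Y_b}(x).
$$
Since $c(x,y)=\frac12\|u\|_2^2$, the maximum property and (iii) give
$$
\varphi(e^{\varepsilon^2Y_b}x)-\varphi(x)\le\tfrac12\|u+\varepsilon^2v_\varepsilon+\varepsilon w_{a_\varepsilon}\|_2^2-\tfrac12\|u\|_2^2
\le\varepsilon^2\big(\langle u,v\rangle+\tfrac12\|w_a\|_2^2\big)+o(\varepsilon^2).
$$
Hence
$$
p\cdot Y_b(x)\le D_{Y_b}^+\varphi(x)\le\langle u,v\rangle+\tfrac12\|w_a\|_2^2 .
$$
This holds for all rational $b$ in a nonempty open set, which proves the spanning assertion.

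Now let $b\to Lv_0+\eta^2\sum\bar a_j^2q_j$, and then let $\eta\to0$. We get $p\cdot Lv_0\le\langle u,v_0\rangle$. Applying this to $-v_0$ gives equality. As $\delta\to0$, the admissible $v_0$ become dense in $L^2$. ∎

The identity $p\circ L=\langle u,\cdot\rangle$ says that
$$
u_i(t)=p\cdot X_i^t(x)\quad\text{for a.e. }t. \tag{8}
$$
Then $P_t^*p$ solves the normal Hamiltonian system and ends at $p$. Consequently
$$
\gamma(1-t)=\exp_x(-tp),\qquad 0\le t\le1, \tag{9}
$$
so $p$ determines $\gamma$.

## 5. Proof of the main results

Let $K\subset M$ be compact and let $\psi\in C(K)$. Put
$$
\varphi(x)=\min_{y\in K}\big(c(x,y)-\psi(y)\big).
$$
This function is locally $d$-Lipschitz, hence locally Hölder in charts. Call a geodesic from $y\in K$ to $x$ *calibrated* if $y$ attains the minimum defining $\varphi(x)$. In that case $\varphi-c(\cdot,y)$ has a maximum at $x$.

**Proposition 7.** *Under any of (a)–(f), for a.e. $x$ exactly one calibrated geodesic ends at $x$. In cases (a)–(e) it is normal.*

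Existence is clear. For uniqueness we use the following two facts.

**Growth at almost every point.** *For a.e. $x$ and every $k$, if $\Delta_x^{k+1}=\Delta_x^k$, then $\Delta_x^k=T_xM$.*

To see this, note that a smooth function vanishes to infinite order at each density point of its zero set. Consider, in a chart, the countably many minors of matrices whose columns are brackets of the $X_i$. At a.e. $x$, every such minor that vanishes does so to infinite order.

At such a point, suppose that $\Delta_x^{k+1}=\Delta^k_x$. Choose brackets $Z_1,\dots,Z_h$ of length at most $k$ that form a basis of this space. Let $\mathfrak M$ be the module of germs generated by the $Z_j$ and by the vector fields vanishing to infinite order at $x$. By Cramer's rule, $\mathfrak M$ contains all brackets of length at most $k+1$. Hence $[X_i,\mathfrak M]\subset\mathfrak M$, and $\mathfrak M$ contains all brackets. So $h=n$.

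It follows that corank at most two implies (b). It also follows that (a) implies (b) when $r\ge3$, and (c) when $r=2$.

**The Chitour–Jean–Trélat theorem** [CJT, Theorem 2.4]. *There is a Whitney $C^\infty$ open and dense set $\mathcal O_r$ of rank-$r$ distributions for which every nontrivial singular curve has corank one and minimal order.*

Corank one means that the abnormal lift $\lambda$ is unique up to a scalar. Minimal order means that, for a.e. $t$, the Goh matrix $(\lambda(t)\cdot[Y_i,Y_j])$ of a local frame has rank $r-1$. For even $r$, the matrix is first augmented by the row of Poisson brackets of its Pfaffian with the Hamiltonians $\lambda\cdot Y_j$.

We use only this consequence. Along a nonconstant singular geodesic, for a.e. $t$, the covector $\lambda(t)$ does not annihilate $\Delta^2$ if $r\ge3$, and does not annihilate $\Delta^3$ if $r=2$.

### Proof of Proposition 7 in cases (a)–(e)

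Let $\mathcal Y$ be the Lie algebra over $\mathbb Q$ generated by $X_1,\dots,X_m$. It is countable. Fix a point $x$ at which Lemma 3, the growth property and the relevant hypothesis hold, and let $p$ be given by Lemma 3. We show that every calibrated geodesic $\gamma$ ending at $x$ satisfies (9).

If $\gamma$ is constant, then $\varphi(e^{\pm sX_i}x)-\varphi(x)\le s^2/2$. So $p$ annihilates $\Delta_x$, and (9) holds.

Let $\gamma$ be nonconstant, and take $\xi$ from Lemma 5. It suffices to check the first hypothesis of Proposition 6 with $Y_1,\dots,Y_h\in\mathcal Y$. If $\mathcal S(\gamma)=T_xM$, this follows from bracket generation. So suppose that $\mathcal S(\gamma)\neq T_xM$, and let $\alpha\ne0$ annihilate it.

*Case (b).* Since $\Delta_x^2\subset\mathcal S(\gamma)$, we have $\mathcal S(\gamma)=\Delta^2_x$. This is a hyperplane spanned by values of fields in $\mathcal Y$. By the growth property, $\Delta_x^3=T_xM$. So $\alpha$ is cubic by Lemma 5.

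*Case (c).* Take a local frame $Z_1,Z_2$ of $\Delta$ with $Z_1(x)=\xi$. The brackets $[Z_i,[Z_2,Z_1]]$ span $\Delta^3_x$ modulo $\Delta^2_x$. Thus, in rank two,
$$
S_x(\xi)=\Delta_x^3\quad\text{for every point }x\text{ and every }\xi\ne0. \tag{10}
$$
So $\mathcal S(\gamma)=\Delta^3_x$ is a hyperplane spanned by values of fields in $\mathcal Y$, and $\Delta_x^4=T_xM$.

The bilinear form defined by $Q(Z_i,Z_j)=\alpha\cdot[Z_i,[Z_j,[Z_2,Z_1]]](x)$ is therefore nonzero. It is symmetric by the Jacobi identity. For $Z=e_1Z_1+e_2Z_2$ with constant coefficients,
$$
\alpha\cdot\operatorname{ad}_Z^3Z_1(x)=e_2\,Q(Z,Z),
$$
which is a nonzero polynomial in $(e_1,e_2)$. So $\alpha$ does not annihilate $C_x(\xi)$, and it is cubic by Lemma 5.

*Case (d).* Lemma 5 gives $T_xM=S_x(\xi)\subset\mathcal S(\gamma)$, so no such $\alpha$ exists.

*Case (e).* Since $\alpha\circ L=0$, the curve $\lambda(t)=P_t^*\alpha$ is an abnormal lift of $\gamma$. By Lemma 5 it annihilates $S_{\gamma(t)}(\dot\gamma(t))$ for a.e. $t$ near $1$. This space contains $\Delta^2_{\gamma(t)}$, and by (10) it equals $\Delta^3_{\gamma(t)}$ if $r=2$. This contradicts the Chitour–Jean–Trélat theorem, so again no such $\alpha$ exists.

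Proposition 6 now gives (9) in every case. ∎

### Proof of Proposition 7 in case (f)

Cover $M$ by countably many open sets on which the line field has a unit section $W$, and use both signs of $W$. For $z$ in such a set, let $\gamma_z:\mathbb R\to M$ be the unit-speed leaf with $\gamma_z(0)=z$ and $\dot\gamma_z(0)=W(z)$. Its minimal control $u_z(t)$ is smooth in $(t,z)$. A nonconstant singular geodesic is injective, so it runs monotonically along a leaf.

Add the fields $W$ to $\mathcal Y$. For each rational $\rho>0$, fix a countable dense set of controls $w\in C([-\rho,0],\mathbb R^m)$, closed under change of sign. Let $F_s(z)$ be the endpoint of the trajectory that starts at $\gamma_z(-\rho)$ and has control $u_z+sw$ on $[-\rho,0]$. These deformations form a countable set $\mathcal F$. Take $x$ and $p$ as in Lemma 3.

Suppose first that all calibrated geodesics ending at $x$ are singular or constant. Fix a sign of $W$. Each such geodesic is the arc of $\gamma_x$ from $\gamma_x(-\ell)$ to $x$, for some $\ell\in\mathbb R$. For $s$ of either sign,
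$$
\varphi(\gamma_x(s))-\varphi(x)\le\tfrac12(\ell+s)^2-\tfrac12\ell^2 .
$$
Lemma 3, applied to $\pm W$, gives $\ell=p\cdot W(x)$. So the geodesic is unique.

Suppose instead that some calibrated geodesic is nonsingular. Proposition 6 applies to every such geodesic with $h=n$. They all satisfy (9), and the spanning hypothesis of Lemma 3(2) holds. A constant calibrated geodesic satisfies (9) as before.

Any remaining calibrated geodesic is $\gamma_x|_{[-\ell,0]}$, with $\ell>0$, for one sign of $W$. For $\rho<\ell$,
$$
d(\gamma_x(-\ell),F_s(x))\le\ell+s\langle u_x,w\rangle+O(s^2).
$$
Hence $p\cdot\dot F(x)\le D_F^+\varphi(x)\le\ell\langle u_x,w\rangle$. Using $\pm w$ gives equality. Here $\dot F(x)$ is the differential of the endpoint map applied to $w$. By density, letting $\rho\uparrow\ell$ and rescaling time to $[0,1]$, we obtain (8). So this geodesic also satisfies (9). ∎

**Example.** The model filiform algebra has a basis $X,Y_0,\dots,Y_k$, with nonzero brackets $[X,Y_j]=Y_{j+1}$ for $j<k$, and $\Delta=\operatorname{span}(X,Y_0)$. Along an abnormal lift put $h_j=\lambda\cdot Y_j$, and let $\sigma(t)$ be the integral of the $X$-control. Then $\dot h_j=\dot\sigma h_{j+1}$, with $h_{k+1}=0$, so
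$$
0=h_0(t)=\sum_jh_j(0)\,\sigma(t)^j/j! .
$$
This polynomial in $\sigma$ is nonzero, because $\lambda\neq0$ and $\lambda\cdot X=0$. So $\sigma$ is constant, and the curve is tangent to $Y_0$. Thus (f) holds.

### Proof of Theorem 1

An optimal plan $\pi$ exists [V, Theorem 4.1]. Let $K_j$ be a compact exhaustion of $M$. For large $j$, the normalized restriction of $\pi$ to $K_j\times K_j$ is optimal between its own marginals [V, Theorem 4.6]. Its first marginal is absolutely continuous.

By Kantorovich duality [V, Theorem 5.10], this restriction is concentrated on $\{\varphi(x)+\psi(y)=c(x,y)\}$, for some $\psi\in C(K_j)$ and the associated $\varphi$. By Proposition 7, it is concentrated on a graph, and almost every pair on that graph is joined by a unique geodesic. In cases (a)–(e) this geodesic is normal.

Letting $j\to\infty$, we see that almost every conditional measure $\pi_x$ is a Dirac mass. So every optimal plan is induced by a map. The average of two optimal plans is optimal, and hence is also induced by a map. This forces the two plans to coincide. ∎

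### Proof of Corollary 2

By Theorem 1, an optimal dynamical plan with absolutely continuous initial measure is concentrated on a set of geodesics with pairwise distinct starting points. Such a set is non-branching.

For the second assertion, apply Proposition 7 with $K=\{y\}$. In cases (a)–(e), for a.e. $x$ the geodesic from $y$ to $x$ is unique and normal. If it is also singular, then $x$ is a critical value of $\exp_y$, because $\exp_y$ factors through the endpoint map. These critical values form a null set by Sard's theorem. In case (f), all singular curves from $y$ lie in a single leaf, which is a null set. ∎

## References

- **[ABB]** A. Agrachev, D. Barilari, U. Boscain, *A Comprehensive Introduction to Sub-Riemannian Geometry*, Cambridge Univ. Press, 2020.
- **[AL]** A. Agrachev, P. Lee, Optimal transportation under nonholonomic constraints, *Trans. Amer. Math. Soc.* 361 (2009), 6019–6047.
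- **[AR]** L. Ambrosio, S. Rigot, Optimal mass transportation in the Heisenberg group, *J. Funct. Anal.* 208 (2004), 261–301.
- **[B]** Z. Badreddine, Mass transportation on sub-Riemannian structures of rank two in dimension four, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 36 (2019), 837–860.
- **[BMS]** F. Boarotto, R. Monti, A. Socionovo, Higher order Goh conditions for singular extremals of corank 1, arXiv:2202.00300.
- **[BPR]** A. Belotto da Silva, A. Parusiński, L. Rifford, Abnormal singular foliations and the Sard conjecture for generic co-rank one distributions, arXiv:2310.20284.
- **[BR]** S. Borza, L. Rizzi, Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures, arXiv:2505.09681.
- **[CH]** F. Cavalletti, M. Huesmann, Existence and uniqueness of optimal transport maps, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 32 (2015).
- **[CJT]** Y. Chitour, F. Jean, E. Trélat, Genericity results for singular curves, *J. Differential Geom.* 73 (2006), 45–73.
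- **[CM]** F. Cavalletti, A. Mondino, Optimal maps in essentially non-branching spaces, *Commun. Contemp. Math.* 19 (2017).
- **[FR]** A. Figalli, L. Rifford, Mass transportation on sub-Riemannian manifolds, *Geom. Funct. Anal.* 20 (2010), 124–159.
- **[HZ]** B.-X. Han, Z.-N. Zhu, Stability of optimal transport on sub-Riemannian manifolds, arXiv:2610.09688.
- **[LRT]** A. Lerario, L. Rizzi, D. Tiberio, A sub-Riemannian endpoint map with no regular values, arXiv:2609.05991.
- **[R]** L. Rifford, Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry, *J. Dyn. Control Syst.* 29 (2023).
- **[V]** C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
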